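\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage{amsmath}

\newtheorem{theorem}{Theorem}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{proposition}[Theorem]{Proposition}
\newtheorem{lemma}[Theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[Theorem]{Definition}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\LL}{\mathbb{L}}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\gldim}{gl\,dim}

\title[On the Freeness of Whitehead Products]{On the Freeness of Whitehead Products:\\ a Counterexample to the Avramov--F\'elix Conjecture in Category Two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

The Whitehead product \cite{W} turns the rational homotopy groups
\[
L_X=\pi_*(\Omega X)\otimes\Q
\]
of a simply connected space into a graded Lie algebra. For a wedge of spheres this Lie algebra is free \cite{Hi}. Gray \cite{Gr} carried the product, and the decomposition of a wedge by iterated products, over to co-H spaces. A wedge is thus the standard space in which Whitehead products satisfy no accidental relations, and a basic question is which spaces contain one.

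Let $X$ be simply connected, of finite type and of finite Lusternik--Schnirelmann category. F\'elix, Halperin and Thomas (\cite{FHT82}, \cite[\S33]{FHT}) showed that either $L_X$ is finite dimensional or it grows exponentially. In the second case $X$ is called hyperbolic. The conjecture of Avramov and F\'elix (\cite{Av}, \cite[\S39]{FHT}) offers a reason for this growth: \emph{if $X$ is hyperbolic, then $L_X$ contains a free graded Lie algebra on two generators.} Equivalently, some map
\[
S^a\vee S^b\to X
\]
is injective on rational homotopy groups. This is known when $L_X$ has depth one \cite{BJ}, and Avramov \cite{Av} proved its analogue for local rings of small codepth. Spaces of category two were studied in \cite{FHT84}. Several predictions of the conjecture, beginning with exponential growth, have been established without it.

We show here that the conjecture, in this generality, is false. It fails for a complex built from $S^3\vee S^3$ by killing Whitehead products.

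\begin{theorem}\label{theor1}
There is a CW complex
\[
X=(S^3\vee S^3)\cup e^{n_1}\cup e^{n_2}\cup\cdots,\qquad n_1<n_2<\cdots,
\]
in which each cell is attached to $S^3\vee S^3$ by a Whitehead product, such that:
\begin{itemize}
\item[(a)] $X$ is hyperbolic and has category two;
\item[(b)] $L_X$ contains no free graded Lie algebra on two generators.
\end{itemize}
The dimensions $n_i$ can be made to exceed any given sequence.
\end{theorem}

In particular the generalized products of \cite{Gr} are never independent in $X$.

\begin{theorem}\label{theor2}
Let $Y$ be a simply connected co-H space which maps to $X$ injectively on rational homotopy groups. Then $Y$ is rationally a point or a single sphere. Thus $Y$ cannot be a wedge $G\vee H$ of two rationally nontrivial co-H spaces.
\end{theorem}

Both results come from the following Lie algebra.

\begin{theorem}\label{theor3}
There is an infinite dimensional graded Lie algebra $L$ over $\Q$, generated by two elements of degree one, such that:
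\begin{itemize}
\item[(a)] $L$ has global dimension two, and $UL$ has Hilbert series
\[
\Bigl(1-2t+\sum_{i\geq1}t^{d_i}\Bigr)^{-1},
\]
where $d_1<d_2<\cdots$ can be made to exceed any given sequence;
\item[(b)] every graded subalgebra of dimension at least two contains two linearly independent homogeneous elements which commute;
\item[(c)] the domain $UL$ does not satisfy the Ore condition.
\end{itemize}
\end{theorem}

Commuting elements of a free Lie algebra are proportional, so (b) rules out free subalgebras. The complex $X$ has infinitely many cells. The restriction of the conjecture to finite complexes, and Avramov's version for local rings, are not settled here. Theorem~\ref{theor1} shows that a proof for finite complexes would need more than finite category, finite depth or finite global dimension.

The plan of destroying free subalgebras one at a time while keeping a presentation aspherical is borrowed from Ol'shanskii's torsion free monster groups \cite{O}. We keep the presentation aspherical by using the inert elements of Anick \cite{An} and Halperin--Lemaire \cite{HL}. No small cancellation theory is used. Its place is taken by a condition on torsion in tensor powers, together with a nil algebra in the spirit of Golod \cite{Go} and Lenagan--Smoktunowicz \cite{LS}. Theorem~\ref{theor3}(c) is a Lie analogue of the existence of nonamenable groups without free subgroups; for the link between amenability and the Ore condition see \cite{Ba}.

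Our conventions are as follows. The ground field is $\Q$. Until we return to spaces, Lie algebras are ordinary ones, without signs. They are graded by some $\mathbb Z^s$, and the first coordinate is called the degree. Lie algebras live in positive degrees and are finite dimensional in each degree. Unless stated otherwise, modules are graded right modules, bounded below and finite dimensional in each degree. Subalgebras, ideals and filtrations are homogeneous for the whole grading. We write $\LL(E)$, $T(E)$ and $S(E)$ for the free Lie, tensor and symmetric algebras.

We use some standard facts freely. Enveloping algebras are domains. We have $\gldim L\leq2$ if and only if $H_3(L)=0$, and this property passes to subalgebras. If it holds, then $L$ is either abelian of dimension at most two or infinite dimensional. A Lie algebra is free if and only if $H_2=0$, and subalgebras of free Lie algebras are free. Homogeneous elements of a free Lie algebra which are linearly independent in $H_1$ extend to a free generating set.

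Section~\ref{sec1} contains general lemmas on torsion, inert elements and Engel algebras. Section~\ref{sec2} treats a free Lie algebra with operators, and its two main results are \ref{prop2.3} and \ref{prop2.6}. These are combined in section~\ref{sec3} to give the inductive step \ref{prop3.3}. Theorem~\ref{theor3} follows from \ref{prop3.3}, and Theorems~\ref{theor1} and \ref{theor2} follow from Theorem~\ref{theor3}.

\section{}\label{sec1}

We begin with torsion. Tensor products of modules carry the diagonal action.

\begin{definition}\label{def1.1}
A $\Gamma$-module $C$ is \emph{torsion free} if $xu\neq0$ whenever $0\neq x\in C$ and $0\neq u\in U\Gamma$. It is \emph{weakly torsion free} if $C^{\otimes k}$ is torsion free for some $k\geq1$.
\end{definition}

Both properties pass to submodules, and the first passes to extensions.

\begin{lemma}\label{lem1.2}
Let $\Sigma$ be a subalgebra of $\Gamma$.
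\begin{itemize}
\item[(a)] If the $\Gamma$-module $C$ is torsion free, so is $C\otimes D$ for every $\Gamma$-module $D$.
\item[(b)] If the $\Sigma$-module $D$ is torsion free, so is the induced $\Gamma$-module $D\otimes_{U\Sigma}U\Gamma$.
\item[(c)] Let $C$ be a $\Gamma$-module with a torsion free submodule $C_0$ such that $C/C_0$ is induced from $\Sigma$. If $C$ is weakly torsion free over $\Sigma$, then it is weakly torsion free over $\Gamma$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) The submodules $C\otimes D_{\geq j}$ filter $C\otimes D$, and the quotients are sums of copies of $C$.

(b) Put $V=\Gamma/\Sigma$ and filter $U\Gamma$ by the subspaces $U\Sigma\cdot(\Q+\Gamma)^n$. By the Poincar\'e--Birkhoff--Witt theorem the associated graded algebra is $U(\Sigma\ltimes V)=U\Sigma\otimes S(V)$, and the associated graded module is $D\otimes S(V)$. It suffices to show that this module is torsion free. For $u\in U\Sigma$ and monomials $\sigma,\tau\in S(V)$ we have
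\[
(x\otimes\sigma)u\tau=xu\otimes\sigma\tau+\text{terms whose second factor has larger degree.}
\]
Order the monomials by degree and then lexicographically. The coefficient of the least monomial in a product is the product of the two corresponding coefficients, and this is nonzero.

(c) Let $C/C_0=D\otimes_{U\Sigma}U\Gamma$, and let $C^{\otimes k}$ be torsion free over $\Sigma$. By (a), $C_0\otimes C^{\otimes k}$ is torsion free over $\Gamma$. By (a) and (b), so is
\[
(C/C_0)\otimes C^{\otimes k}\cong(D\otimes C^{\otimes k})\otimes_{U\Sigma}U\Gamma .
\]
Hence $C^{\otimes(k+1)}$ is torsion free over $\Gamma$.
\end{proof}

\begin{lemma}\label{lem1.3}
Let $B$ be a Lie algebra, $A$ a finite matrix over $UB$, and $M$ any nonzero left $B$-module. If $A$ acts injectively on column vectors over $M$, then it acts injectively on column vectors over $UB$.
\end{lemma}

\begin{proof}
The left module $M\otimes UB$ is filtered by the submodules $M\otimes(UB)_{\geq j}$, whose intersection is zero, and the quotients are sums of copies of $M$. So $A$ acts injectively on column vectors over $M\otimes UB$. But $M\otimes UB$ is a nonzero free module.
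\end{proof}

Next we recall inert elements (\cite{An}, \cite{HL}). Write $h_\Gamma$ for the Hilbert series of $U\Gamma$ with respect to degree. Let $0\neq w\in\Gamma$ be homogeneous of degree $d$, and let $I$ be the ideal it generates. We write $\Gamma/w$ for $\Gamma/I$. More generally, if $G$ is an ideal of $\Gamma$ containing $w$, we write $G/w$ for $G/I$. Now $h_\Gamma=h_Ih_{\Gamma/w}$, and $H_1(I)$ is a cyclic $U(\Gamma/w)$-module generated by $w$. Therefore, coefficient by coefficient,
\begin{equation}\label{eq1}
h_\Gamma\leq\frac{h_{\Gamma/w}}{1-t^dh_{\Gamma/w}} .
\end{equation}
Equality holds exactly when $I$ is a free Lie algebra and $H_1(I)$ is a free module on $w$. In that case $w$ is called \emph{inert}. Equality can also be written $h_{\Gamma/w}^{-1}=h_\Gamma^{-1}+t^d$.

By a filtration of $\Gamma$ we mean a chain $\Gamma=F^0\supset F^1\supset\cdots$ with $[F^i,F^j]\subset F^{i+j}$, which reaches zero in each degree. The Lie algebra $\gr\Gamma$ has one more grading than $\Gamma$. Subalgebras and quotients are given the induced filtrations.

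\begin{lemma}\label{lem1.4}
Let $G$ be an ideal of $\Gamma$ and let $w\in G$ be homogeneous.
\begin{itemize}
\item[(a)] If $w$ is inert in $\Gamma$ and $\gldim G\leq2$, then $\gldim G/w\leq2$.
\item[(b)] Suppose that $\Gamma$ is filtered and that the initial form $\bar w$ of $w$ is inert in $\gr\Gamma$. Then $w$ is inert in $\Gamma$, and
\[
\gr(\Gamma/w)=(\gr\Gamma)/\bar w,\qquad \gr(G/w)=(\gr G)/\bar w .
\]
\end{itemize}
\end{lemma}

\begin{proof}
(a) The ideal $I$ generated by $w$ is free. The module $H_1(I)$ is free over $U(\Gamma/w)$, hence over $U(G/w)$. The Hochschild--Serre spectral sequence then shows that $H_3(G)\to H_3(G/w)$ is onto.

(b) The ideal $\gr I$ contains $\bar w$, so $h_{\Gamma/w}\leq h_{(\gr\Gamma)/\bar w}$. The right side of (\ref{eq1}) is strictly monotone in $h_{\Gamma/w}$. Substituting $h_{(\gr\Gamma)/\bar w}$ in it gives $h_{\gr\Gamma}=h_\Gamma$. Thus equality holds in (\ref{eq1}), and $h_{\Gamma/w}=h_{(\gr\Gamma)/\bar w}$. So $w$ is inert and $\gr I$ is generated by $\bar w$.
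\end{proof}

Call a Lie algebra \emph{Engel} if the adjoint action of each homogeneous element is locally nilpotent. Abelian and finite dimensional Lie algebras are Engel. The next lemma is a simple instance of the scarcity of Engel elements proved in \cite{FHT99}.

\begin{lemma}\label{lem1.5}
Suppose that $\gldim G\leq2$ and that $J$ is an ideal with $G/J$ Engel. If $K\subset G$ is an infinite dimensional subalgebra, then $K\cap J$ is infinite dimensional.
\end{lemma}

\begin{proof}
If not, then for large $n$ the subalgebra $K_{\geq n}$ embeds in $G/J$, and so is Engel. Choose an ideal $I$ of codimension one in $K_{\geq n}$, and a homogeneous element $a$ outside it. The exact sequence
\[
0=H_3(K_{\geq n})\to H_2(I)\xrightarrow{a}H_2(I)
\]
shows that $a$ acts injectively on $H_2(I)$. It also acts locally nilpotently, so $H_2(I)=0$ and $I$ is free. A free Engel algebra has dimension at most one, whereas $I$ is infinite dimensional.
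\end{proof}

\section{}\label{sec2}

This section deals with a free Lie algebra on which another Lie algebra acts linearly. We show first that the commutator of two independent generators is inert, and then that independent elements can be found after passing to an ideal with Engel quotient.

\begin{definition}\label{def2.1}
A \emph{pair} $(\Gamma,G)$ is a Lie algebra $\Gamma$ with an ideal $G$ such that $\gldim G\leq2$. The pair is \emph{split} if
\[
\Gamma=Q\ltimes\LL(E),\qquad G=\LL(E),
\]
where $E$ is a weakly torsion free $Q$-module and bracket length in $\LL(E)$ is one of the gradings.
\end{definition}

Let $(\Gamma,G)$ be split, let $J\subset G$ be an ideal of $\Gamma$, and put $B=G/J$, so that $\Gamma/J=Q\ltimes B$. Splitting off the first letter gives a map $J\subset E\otimes T(E)\to E\otimes UB$. This induces the Magnus embedding
\begin{equation}\label{eq2}
\partial\colon H_1(J)\hookrightarrow E\otimes UB=E\otimes_{UQ}U(\Gamma/J).
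\end{equation}
It is injective because $H_1(J)=H_1(G;UB)$ is the kernel of $E\otimes UB\to UB$. It is a map of $\Gamma/J$-modules, where on the target $Q$ acts diagonally and $B$ acts by right multiplication.

\begin{lemma}\label{lem2.2}
\textup{(a)} Let $J$ be a free ideal of a Lie algebra $\Gamma$, and suppose that $H_1(J)$ is weakly torsion free over $\Gamma/J$. Filter $\Gamma$ by
\[
\Gamma\supset J\supset[J,J]\supset[[J,J],J]\supset\cdots .
\]
Then $(\gr\Gamma,\gr J)$ is a split pair, with generating module $H_1(J)$.

\textup{(b)} If $(\Gamma,G)$ is split, the hypotheses of \textup{(a)} hold for every ideal $J$ of $\Gamma$ contained in $G$.
\end{lemma}

\begin{proof}
For (a), we have $\gr\Gamma=(\Gamma/J)\ltimes\LL(H_1(J))$, and the new grading is bracket length. For (b), the ideal $J$ is free because $G$ is. The module $E\otimes UB$ is weakly torsion free over $Q$ by \ref{lem1.2}(a). It is therefore weakly torsion free over $\Gamma/J$, by \ref{lem1.2}(c) with $C_0=0$. Now use (\ref{eq2}).
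\end{proof}

\begin{proposition}\label{prop2.3}
Let $(\Gamma,G)$ be split. Suppose that $c_1,c_2\in E$ are homogeneous and linearly independent over $UQ$. Then $w=[c_1,c_2]$ is inert in $\Gamma$. Moreover the ideal $[G,G]/w$ of $\Gamma/w$ is free, and $H_1([G,G]/w)$ is weakly torsion free over $\Gamma/[G,G]$.
\end{proposition}

\begin{proof}
Put $J=[G,G]$ and $U'=U(\Gamma/J)=U(Q\ltimes E)$, and let $E_0\subset E$ be the free $UQ$-module on $c_1,c_2$. Under (\ref{eq2}) the class of $w$ becomes
\[
\omega=c_1\otimes c_2-c_2\otimes c_1\in E_0\otimes S(E)\subset E\otimes S(E).
\]
Since $E_0\otimes S(E)$ is a free $U'$-module of rank two, $\omega U'$ is free on $\omega$.

Lift a homogeneous basis of $U'$ to $U\Gamma$ and apply its elements to $w$ by the adjoint action. The resulting elements of $J$ are linearly independent in $H_1(J)$, so they are part of a free generating set. The ideal of $J$ which they generate is the ideal of $\Gamma$ generated by $w$. Hence $J/w$ is free, and
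\[
H_1(J/w)=H_1(J)/\omega U'\subset C:=(E\otimes S(E))/\omega U'.
\]
If $d$ is the degree of $w$, it follows that $h_{J/w}^{-1}=h_J^{-1}+t^dh_{\Gamma/J}$. Dividing by $h_{\Gamma/J}$ shows that $w$ is inert.

It remains to show that $C$ is weakly torsion free. There is an exact sequence
\[
0\to C_0\to C\to(E/E_0)\otimes S(E)\to0,\qquad C_0=(E_0\otimes S(E))/\omega U'.
\]
The last term is induced from $Q$. The module $C_0$ is induced from the abelian subalgebra of $Q\ltimes E$ spanned by $c_1$ and $c_2$, namely from the module
\[
\Q[c_1,c_2]^2/(c_2,-c_1)\Q[c_1,c_2].
\]
This is isomorphic to an ideal of $\Q[c_1,c_2]$, so $C_0$ is torsion free by \ref{lem1.2}(b).

By \ref{lem1.2}(c), we need only show that $C$ is weakly torsion free over $Q$. As a $Q$-module, $C$ is graded by polynomial degree in $S(E)$. The part of polynomial degree zero is $E$. The remaining part is an extension of $(E/E_0)\otimes S^{>0}(E)$ by a submodule of $C_0$, and $S^n(E)$ embeds in $E^{\otimes n}$. So $C$ has a finite filtration by $Q$-submodules in which each quotient either is torsion free or embeds in a module of the form $E\otimes D$. If $E^{\otimes k}$ is torsion free, then \ref{lem1.2}(a) shows that every tensor product of $k$ such quotients is torsion free. Hence $C^{\otimes k}$ is torsion free over $Q$.
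\end{proof}

Weak torsion freeness does not by itself supply independent elements; indeed every element of $E$ may be torsion. To find them we construct a left $T(E)$-module $M$ on which every tensor of fixed positive length acts nilpotently. Fix a split pair, choose $k$ so that $E^{\otimes k}$ is torsion free, and put $r=2k+1$.

A \emph{pattern} is a row of slots in which certain intervals are marked. These are called \emph{windows}, and each consists of two halves of equal length. We write $\bullet$ for a single slot, juxtaposition for concatenation, and $[RR]$ for two copies of a pattern $R$ enclosed in a new window. Define
\[
P_0=\bullet,\qquad R_N=(\bullet^rP_{N-1})^N,\qquad
P_N=P_{N-1}\bigl(\bullet[R_NR_N]\bigr)^NP_{N-1}\quad(N\geq1).
\]
Each $P_N$ ends on the right with $P_{N-1}$, so there is a limiting pattern $P$ which extends infinitely far to the left. It has the following properties.
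\begin{itemize}
\item[(i)] Two windows are either disjoint, or one lies inside a half of the other. The two halves of a window carry the same pattern, and the leftmost $r$ slots of each half meet no smaller window. In particular the leftmost slots of distinct windows are at least $r$ apart.
\item[(ii)] For each $N\geq1$, every sufficiently long interval of $P$ contains windows whose halves have length divisible by $N$, with right ends in every residue class modulo $N$.
\end{itemize}
Property (i) is clear from the definition. For (ii), note that the length of $R_N$ is divisible by $N$, so the right ends of the $N$ new windows of $P_N$ lie in distinct residue classes. Also $P_N$ begins and ends with $P_{N-1}$, and consists of copies of $P_{N-1}$ separated by at most $r+1$ slots. By induction, $P$ consists of copies of $P_N$ separated by at most $r+1$ slots. So every sufficiently long interval contains a copy of $P_N$.

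Identify the factors of $E^{\otimes n}$ with the rightmost $n$ slots of $P$. For each window contained in these slots, take the subspace of tensors fixed by the interchange of its two halves. Let $M_n$ be the quotient of $E^{\otimes n}$ by the sum of these subspaces. Then
\[
M=\bigoplus_{n\geq0}M_n
\]
is a quotient of $T(E)$ by a homogeneous left ideal which is invariant under $Q$. Note that $M_0=\Q$ and $M_1=E$.

\begin{lemma}\label{lem2.4}
For $N\geq1$, every $a\in E^{\otimes N}$ acts nilpotently on $M$.
\end{lemma}

\begin{proof}
By (ii), there is an $m$, independent of $n$, with the following property. In a product $a^mv$ with $v\in E^{\otimes n}$, the slots occupied by $a^m$ contain a window each half of which is filled by a whole number of copies of $a$. The product is then fixed by the interchange of these halves, so it vanishes in $M$.
\end{proof}

No single element can therefore act injectively on $M$. A pair of elements does much better. In the next lemma $v\cdot q$ denotes the diagonal action of $q\in UQ$ on $v\in T(E)$, and $x^j=x^{\otimes j}$.

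\begin{lemma}\label{lem2.5}
Let $x_1,x_2\in E$ be linearly independent homogeneous elements of the same degree. Let $q$ run over a finite subset of a homogeneous basis of $UQ$. If $m_q\in M$ satisfy
\[
\sum_q(x_1^r\cdot q)\,m_q=0=\sum_q(x_2^r\cdot q)\,m_q ,
\]
then every $m_q$ is zero.
\end{lemma}

\begin{proof}
By \ref{lem1.2}(a), $E^{\otimes j}$ is torsion free for $j\geq k$. So for such $j$ and for $\beta=1,2$, the tensors $x_\beta^j\cdot q$ are linearly independent as $q$ varies. Furthermore
\begin{equation}\label{eq3}
(x_1^j\cdot UQ)\cap(x_2^j\cdot UQ)=0\qquad(j\geq k+1).
\end{equation}
Indeed, suppose that $x_1^j\cdot u_1=x_2^j\cdot u_2$. The components whose first factor has the degree of $x_1$ give
\[
x_1\otimes(x_1^{j-1}\cdot u_1)=x_2\otimes(x_2^{j-1}\cdot u_2).
\]
Both sides must vanish, and so $u_1=u_2=0$.

Suppose the lemma is false. We may assume that all the $m_q$ lie in one $M_n$. The elements
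\[
F_\beta=\sum_q(x_\beta^r\cdot q)\otimes m_q\in E^{\otimes r}\otimes M_n\qquad(\beta=1,2)
\]
are nonzero and map to zero in $M_{n+r}$. So some window has its leftmost slot among the $r$ new slots. By (i) there is exactly one such window. Say it covers $j$ of the new slots, where $1\leq j\leq r$. Again by (i),
\[
E^{\otimes r}\otimes M_n=E^{\otimes(r-j)}\otimes W\otimes W\otimes M_p
\]
for some $p$. Here the two copies of $W$ come from the two halves of the window, and $W=E^{\otimes j}\otimes W'$. The kernel of the map to $M_{n+r}$ consists of the tensors symmetric in the two copies of $W$. Call the factor $E^{\otimes j}$ of $W$ its \emph{head}. The head of the left copy consists of new slots, while the whole right copy belongs to $M_n$.

Suppose first that $j\geq k+1$. Let $Z\subset E^{\otimes j}$ be the smallest subspace such that every $m_q$ has the head of the right copy of $W$ in $Z$. Then $Z\neq0$. Since the $x_\beta^r\cdot q$ are linearly independent, $Z$ is also the smallest such subspace for $F_\beta$. By symmetry, it is the smallest subspace containing the head of the left copy in $F_\beta$. But
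\[
x_\beta^r\cdot q\in E^{\otimes(r-j)}\otimes(x_\beta^j\cdot UQ),
\]
so $Z\subset x_\beta^j\cdot UQ$ for both values of $\beta$. This contradicts (\ref{eq3}).

Suppose now that $j\leq k$, so that $r-j\geq k$. Let $\delta$ be the largest degree of any $q$ with $m_q\neq0$. The component of $F_\beta$ in which the factor $E^{\otimes(r-j)}$ has the largest possible degree is
\[
\sum_{\deg q=\delta}(x_\beta^{r-j}\cdot q)\otimes x_\beta^j\otimes m_q .
\]
It is symmetric in the two copies of $W$, and the tensors $x_\beta^{r-j}\cdot q$ are linearly independent. Hence $x_\beta^j\otimes m_q$ is symmetric for each $q$ of degree $\delta$. So in each such $m_q$ the head of the right copy lies in $\Q x_1^j$ and also in $\Q x_2^j$. These lines are distinct, so $m_q=0$. This contradicts the choice of $\delta$.
\end{proof}

\begin{proposition}\label{prop2.6}
Let $(\Gamma,G)$ be split. Suppose that the part of $E$ of lowest degree contains six linearly independent elements
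\[
x_1,\ x_2,\ e_{11},\ e_{12},\ e_{21},\ e_{22}
\]
of the same multidegree. Then there is an ideal $J\subset G$ of $\Gamma$ with $G/J$ Engel, and there are homogeneous elements $c_1,c_2\in J$ in the subalgebra generated by these six, whose classes in $H_1(J)$ are linearly independent over $U(\Gamma/J)$.
\end{proposition}

\begin{proof}
Let $J$ be the set of elements of $G=\LL(E)$ which annihilate $M$. It is a homogeneous ideal of $\Gamma$, and $B=G/J$ acts faithfully on $M$. A homogeneous element of $B$ has a single bracket length. By \ref{lem2.4} it is a nilpotent operator, so its adjoint action on $B$ is nilpotent. Thus $B$ is Engel.

Choose $m$ so that $(\operatorname{ad}x_1)^m=0$ on $B$, and put $f=x_1^m\in UB$. Since $M_1=E$, we have $x_1\neq0$ in $B$, and so $f\neq0$. Using left normed brackets, define
\[
c_\alpha=\sum_{\beta=1}^2
[\,e_{\alpha\beta},\underbrace{x_\beta,\dots,x_\beta}_{r},\underbrace{x_1,\dots,x_1}_{m}\,]\in J
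\qquad(\alpha=1,2).
\]
These elements are homogeneous, and
\[
\partial c_\alpha=\sum_\beta e_{\alpha\beta}\otimes x_\beta^rf+\text{terms with first factor $x_1$ or $x_2$.}
\]
Let $\phi_{\alpha\beta}\colon E\to\Q$ take the value $1$ on $e_{\alpha\beta}$, and vanish on the other five elements and in all higher degrees. It is a map of $Q$-modules, so $\phi_{\alpha\beta}\otimes1\colon E\otimes UB\to UB$ is a map of $\Gamma/J$-modules.

Suppose that $c_1y_1+c_2y_2=0$ in $H_1(J)$. Fix $\alpha$ and write $y_\alpha=\sum_qq\,t_q$, where $q$ runs over a homogeneous basis of $UQ$ and $t_q\in UB$. Applying $(\phi_{\alpha\beta}\otimes1)\partial$ gives
\[
\sum_q\bigl((x_\beta^rf)\cdot q\bigr)\,t_q=0\qquad(\beta=1,2).
\]
Expand by the coproduct of $UQ$. The result has the form
\[
\sum_q(x_\beta^r\cdot q)\,s_q=0\qquad(\beta=1,2),
\]
where the elements $s_q\in UB$ do not depend on $\beta$. By \ref{lem2.5} and \ref{lem1.3}, every $s_q$ is zero. If $y_\alpha\neq0$, choose $q$ of largest degree with $t_q\neq0$. For this $q$ we have $s_q=ft_q$, which is nonzero because $UB$ is a domain. Hence $y_\alpha=0$.
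\end{proof}

\section{}\label{sec3}

We now isolate a class of pairs in which a relation can be imposed on any infinite dimensional subalgebra without leaving the class. The three theorems follow by doing this infinitely often.

\begin{definition}\label{def3.1}
A pair $(\Gamma,G)$ \emph{reduces} to a pair $(\Gamma',G')$ if there are an ideal $J\subset G$ of $\Gamma$, with $G/J$ Engel, and a filtration of $\Gamma$, such that
\[
(\Gamma',G')=(\gr\Gamma,\gr J).
\]
A subalgebra $K\subset G$ then determines a subalgebra $K'=\gr(K\cap J)$ of $G'$. A pair is \emph{tame} if a finite sequence of reductions, possibly empty, leads from it to a split pair.

A \emph{good relation} in a subalgebra $K\subset G$ is an element $w=[c,c']$, with $c,c'\in K$ homogeneous, such that $w$ is inert in $\Gamma$ and $(\Gamma/w,G/w)$ is a tame pair.
\end{definition}

\begin{lemma}\label{lem3.2}
Suppose that $(\Gamma,G)$ reduces to $(\Gamma',G')$. If $K'$ has a good relation, so does $K$.
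\end{lemma}

\begin{proof}
Let $\bar w=[\bar c,\bar c']$ be a good relation in $K'$. Choose homogeneous $c,c'\in K\cap J$ with initial forms $\bar c,\bar c'$. Since $\bar w\neq0$, it is the initial form of $w=[c,c']$. By \ref{lem1.4}(b), $w$ is inert in $\Gamma$, and by \ref{lem1.4}(a), $(\Gamma/w,G/w)$ is a pair. The quotient $(G/w)/(J/w)=G/J$ is Engel. By \ref{lem1.4}(b) again, the ideal $J/w$ and the induced filtration reduce $(\Gamma/w,G/w)$ to the tame pair $(\Gamma'/\bar w,G'/\bar w)$.
\end{proof}

\begin{proposition}\label{prop3.3}
If $(\Gamma,G)$ is tame, then every infinite dimensional subalgebra $K\subset G$ has a good relation.
\end{proposition}

\begin{proof}
By \ref{lem1.5}, a reduction replaces $K$ by an infinite dimensional subalgebra. So by \ref{lem3.2} we may assume that $(\Gamma,G)$ is split. Then $K$ is free of rank at least two. It therefore contains six linearly independent elements of the same multidegree. Let $N$ be their degree. We make two further reductions, each time using the filtration of \ref{lem2.2}, so that the new pair is again split.

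For the first, take $J=G_{\geq N}$. The quotient $G/J$ is finite dimensional, hence Engel. The six elements remain linearly independent in $H_1(J)$, where they have the lowest degree. So after this reduction the hypothesis of \ref{prop2.6} holds, with the six elements lying in $K$.

For the second, take the ideal $J$ given by \ref{prop2.6}. The elements $c_1,c_2$ of \ref{prop2.6} lie in $K\cap J$, and their initial forms are their classes in $H_1(J)$. So after this reduction $K\cap E$ contains two homogeneous elements which are linearly independent over $UQ$. We call them $c_1,c_2$ again.

By \ref{prop2.3}, $w=[c_1,c_2]$ is inert, and by \ref{lem1.4}(a), $(\Gamma/w,G/w)$ is a pair. The quotient of $G/w$ by $[G,G]/w$ is abelian. By \ref{prop2.3} and \ref{lem2.2}(a), the ideal $[G,G]/w$ reduces $(\Gamma/w,G/w)$ to a split pair. Thus $w$ is a good relation. Two applications of \ref{lem3.2} give a good relation in the original $K$.
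\end{proof}

\begin{proof}[Proof of Theorem~\ref{theor3}]
Let $L_0$ be free on two generators of degree one. The pair $(L_0,L_0)$ is split, with $Q=0$. List all pairs of homogeneous elements of $L_0$ as $(a_i,b_i)$, $i\geq1$. We construct quotients $L_i=L_{i-1}/w_i$ such that each $(L_i,L_i)$ is tame, and the degrees $d_i$ of the $w_i$ increase and are at least four.

Suppose that $L_{i-1}$ has been constructed. If the images of $a_i$ and $b_i$ in $L_{i-1}$ do not commute, let $K$ be the subalgebra they generate. Otherwise let $K=L_{i-1}$. In both cases $K$ is nonabelian and $\gldim K\leq2$, so $K$ is infinite dimensional. Apply \ref{prop3.3} to $K_{\geq n}$, with $n$ as large as we please, and let
\[
w_i=[c_i,c_i']
\]
be the resulting good relation.

Let $L$ be the direct limit of the $L_i$. The map $L_{i-1}\to L$ is an isomorphism in degrees less than $d_i$. Hence $H_3(L)=0$. Since $L$ is nonabelian, it is infinite dimensional. Inertness gives $h_{L_i}^{-1}=h_{L_{i-1}}^{-1}+t^{d_i}$, and so
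\[
h_L^{-1}=1-2t+\sum_{i\geq1}t^{d_i}.
\]
Comparing this with the minimal resolution
\[
0\to H_2(L)\otimes UL\to H_1(L)\otimes UL\to UL\to\Q\to0
\]
shows that $H_2(L)$ is infinite dimensional. This proves (a). It also shows that $(UL)^3$ embeds in $(UL)^2$, which is impossible over an Ore domain. This proves (c).

For (b), take two linearly independent homogeneous elements of the given subalgebra. If they commute there is nothing to prove. If not, they are the images of some $a_i,b_i$, whose images in $L_{i-1}$ do not commute either. So the images of $c_i$ and $c_i'$ in $L$ lie in the given subalgebra, and they commute. They are linearly independent in $L_{i-1}$, because $w_i\neq0$. They remain so in $L$, because their degrees are less than $d_i$.
\end{proof}

To pass to spaces we use the following theorem of Halperin and Lemaire \cite{HL}. Let $Y$ be simply connected of finite type, and attach a cell to $Y$ by a map whose class $w\in L_Y$ is inert. Then the inclusion induces an isomorphism $L_Y/w\cong L_{Y\cup e}$.

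\begin{proof}[Proof of Theorem~\ref{theor1}]
Double all degrees. The $L_i$ become graded Lie algebras in the topological sense, concentrated in even degrees, and $L_0=L_{S^3\vee S^3}$. Lift $c_i$ and $c_i'$ to $L_0$. Nonzero multiples of the lifts come from classes $\alpha_i,\beta_i\in\pi_*(S^3\vee S^3)$. Attach a cell of dimension $n_i=2d_i+2$ along the Whitehead product $[\alpha_i,\beta_i]$. Let $X_i$ be the complex obtained from the first $i$ cells, and let $X$ be their union.

The class of $[\alpha_i,\beta_i]$ in $L_{i-1}$ is a nonzero multiple of the inert element $w_i$. By induction and the theorem just quoted, $L_{X_i}=L_i$. Hence $L_X=L$.

The space $X$ is the mapping cone of a map between wedges of spheres, so its category is at most two. It is simply connected and of finite type, and $L_X$ is infinite dimensional, so it is hyperbolic. A free graded subalgebra of $L_X$ on two generators would be concentrated in even degrees. It would then be an ordinary free Lie algebra, contrary to Theorem~\ref{theor3}(b). In particular $L_X$ is not free, so the category of $X$ is exactly two.
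\end{proof}

\begin{proof}[Proof of Theorem~\ref{theor2}]
A simply connected co-H space $Y$ is rationally a wedge of spheres \cite[\S28]{FHT}, so $L_Y$ is free on the desuspension of $\widetilde H_*(Y;\Q)$. If $L_Y$ embeds in $L_X$, then by Theorem~\ref{theor1}(b) it has at most one generator.
\end{proof}

Each of the finite complexes $X_i$ does satisfy the conjecture. Indeed, by \ref{lem1.5} a tame pair can be reduced to a split pair in such a way that a given infinite dimensional subalgebra stays infinite dimensional. There it contains two homogeneous elements which generate freely, and elements whose initial forms generate freely do so themselves. The free subalgebras disappear only in the limit.

\end{document}
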